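\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\wdw}{\wedge\dots\wedge}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
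\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Higher Chow groups without the admissibility condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, rationally and in characteristic zero, the condition of proper intersection with faces can be removed from the definition of higher Chow groups. In all weights and all degrees, the higher Chow groups of a scheme $X$ are computed by a complex spanned by arbitrary subvarieties of $X\times\Gm^n$, taken up to isogenies of the torus. The differential is a sum of tame symbols.

This complex is obtained from Bolbachan's complex $\Lambda(X,m)$ by omitting one relation, additivity. So his comparison conjecture holds once this relation is omitted. The result is a model of motivic cohomology in which localization, residues, norms and commutativity of the product exist on the level of complexes.
\end{abstract}
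\maketitle

\section{Introduction}
\label{sec:intro}
All abelian groups in this paper are tensored with $\Q$, and $K$ is a field of characteristic zero. A scheme means a separated scheme of finite type over $K$. A variety is an integral scheme, and subvarieties are closed.

Put $\square=\PP^1\setminus\{1\}$. The higher Chow groups of a scheme $X$ are the homology groups of a complex spanned by those subvarieties of $X\times\square^n$ which are \emph{admissible}, that is, meet all faces properly \cite{Blo86,Lev94}. Admissibility is needed to write down the differential, and it causes most of the technical difficulties of the theory. The closure of an admissible cycle need not be admissible, which is why the localization sequence is a hard theorem \cite{Blo94}. Even multiplying one coordinate by another can destroy admissibility.

Bolbachan \cite{Bol23} proposed a way around this. His complex $\Lambda(X,m)$ is spanned by varieties $Y$ over $X$ equipped with an arbitrary element of $\Lambda^nK(Y)^\times$, and its differential is given by tame symbols. He conjectured that it computes higher Chow groups. He proved this for a field in degrees $m-1$ and $m$, and deduced Goncharov's conjecture \cite{Gon95} in degree $m-1$ \cite{Bol24a}. (For later progress on Goncharov's conjecture see \cite{KRS26}.) He also proved that $\Lambda(K,m)$ is zero in degrees $\le 0$ for $m\ge1$ \cite{Bol24b}. His conjecture therefore contains the Beilinson--Soul\'e vanishing conjecture.

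Two separate questions are combined here. The first is whether admissibility can be dropped. The second is whether additivity in the functions, which in Bloch's complex holds at best up to a boundary, can be imposed as an exact relation. We answer the first question affirmatively.

An element of an exterior power is \emph{decomposable} if it has the form $\lambda\, f_1\wdw f_n$ with $\lambda\in\Q$. An \emph{alteration} is a proper, surjective, generically finite morphism of varieties.

\begin{definition}
\label{def:Theta}
Let $X$ be a scheme. The vector space $\Theta_{p,n}(X)$ is generated by symbols $[Y,a,f]$, where $Y$ is a variety of dimension $p$, the morphism $f\colon Y\to X$ is proper, and $a\in\Lambda^nK(Y)^\times$ is decomposable. The relations are
\begin{align}
[\wt Y,\varphi^*a,f\circ\varphi]&=(\deg\varphi)\,[Y,a,f],\label{rel:alt}\\
[Y,\lambda a,f]&=\lambda\,[Y,a,f],\label{rel:scalar}
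\end{align}
for all alterations $\varphi\colon\wt Y\to Y$ and all $\lambda\in\Q$. For $r\in\Z$ put $\Theta_{(r)}(X)=\bigoplus_n\Theta_{r+n,n}(X)$. If $X$ is equidimensional, put $\Theta(X,m)=\Theta_{(\dim X-m)}(X)$, where the $n$-th summand is placed in degree $j=2m-n$.
\end{definition}

The group $\Lambda(X,m)$ is defined in the same way, except that $a$ is arbitrary and the relation $[Y,a+b,f]=[Y,a,f]+[Y,b,f]$ is added. Thus there is a surjection $\Theta(X,m)\to\Lambda(X,m)$. The differential of $\Theta$ is defined in Section \ref{sub:def}.

\subsection{The statement of the main results}
Write $z_r(X,*)$ for the cubical Bloch complex graded by dimension, and $z^m(X,*)=z_{\dim X-m}(X,*)$. The formal properties of $\Theta$ are the same as those of $\Lambda$.

\begin{theorem}
\label{th:properties}
The tame symbols make $\Theta_{(r)}(X)$ a complex with the following properties.
\begin{enumerate}
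\item It is covariant for proper morphisms. For a closed subset $Z\subset X$ there is an exact sequence of complexes
$$0\to\Theta_{(r)}(Z)\to\Theta_{(r)}(X)\to\Theta_{(r)}(X\setminus Z)\to0.$$
\item The sum $\bigoplus_m\Theta(K,m)$ is a graded commutative differential algebra.
\item Sending a subvariety of $X\times\square^n$ to its closure in $X\times(\PP^1)^n$, equipped with the wedge product of the coordinates, defines a morphism of complexes
$$\W\colon z_r(X,*)\to\Theta_{(r)}(X).$$
\end{enumerate}
\end{theorem}

The main result of the paper is the following.

\begin{theorem}
\label{th:main}
For every scheme $X$ and every $r$ the map $\W$ is a quasi-isomorphism. In particular, for equidimensional $X$ and all $m,j$,
$$H^j(\Theta(X,m))\cong CH^m(X,2m-j)\otimes\Q.$$
\end{theorem}

The complex has a simple geometric description. Let $T^n=\Gm^n$, and let $\I$ be the monoid of isogenies $T^n\to T^n$, that is, of integer $n\times n$ matrices with non-zero determinant. Call a subvariety of $X\times T^n$ \emph{rigid} if no subtorus of positive dimension preserves it.

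\begin{theorem}
\label{th:coinvariants}
The group $\Theta_{p,n}(X)$ is the quotient of the group of all $p$-dimensional cycles on $X\times T^n$ by the non-rigid subvarieties and by the relations
$$g_*Z=(\det g)\,Z,\qquad g\in\I.$$
\end{theorem}

In these terms the differential of $Z$ is the sum of its intersections with the boundary divisors of a suitable toric compactification; see \eqref{eq:toric_d}. For example, $\Theta(K,1)$ is spanned by irreducible Laurent polynomials with full-dimensional Newton polytope, and the differential is the sum of the restrictions to facets. Theorem \ref{th:main} says that this complex is a resolution of $K^\times\otimes\Q$.

By the comparison of higher Chow groups with $K$-theory \cite{Lev94}, we get a presentation of every Adams eigenspace in which no general position condition appears.

\begin{corollary}
\label{cor:K}
Let $\mathcal C_{m,j}(K)$ be the quotient of $\Theta_{m-j,\,2m-j}(K)$ by the elements
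$$\sum_{D\subset Y}[D,\partial_D(f_1\wdw f_{2m-j+1})].$$
Here $Y$ is a smooth proper variety of dimension $m-j+1$, the divisors of the $f_i$ are supported on a simple normal crossing divisor, and $\partial_D$ is the tame symbol. Then
$$K^{(m)}_{2m-j}(K)\cong\ker\bigl(d\colon\mathcal C_{m,j}(K)\to\Theta(K,m)_{j+1}\bigr).$$
\end{corollary}

For $j=1$ the generators and relations are the arguments and functional equations of the Chow polylogarithm \cite{Gon05,Bol24b}, with additivity left out. The next corollary is the strong reciprocity law which Goncharov \cite{Gon05} conjectured for polylogarithmic complexes, now for a complex known to compute motivic cohomology.

\begin{corollary}
\label{cor:reciprocity}
The complexes $\Theta(-,m)$ of fields carry norm maps $N$ and residue maps $\partial_x$. For a smooth proper curve $C$ there is a canonical map $h\colon\Theta(K(C),m+1)_{j}\to\Theta(K,m)_{j-2}$ with
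$$dh-hd=\sum_{x\in C}N_{\kappa(x)/K}\circ\partial_x.$$
\end{corollary}

We do not prove the conjecture of \cite{Bol23} for $\Lambda$ itself, nor the Beilinson--Soul\'e or Goncharov conjectures. By Theorem \ref{th:main}, the first of these is equivalent to the acyclicity of the kernel of $\Theta(X,m)\to\Lambda(X,m)$.

\subsection{Preliminary definitions}
\label{sub:prelim}
Let $v$ be a normalized discrete valuation of a field $L$ with residue field $\kappa(v)$. The \emph{tame symbol} \cite{Gon95} is the linear map $\partial_v\colon\Lambda^nL^\times\to\Lambda^{n-1}\kappa(v)^\times$ given by
$$\partial_v(f\wedge u_2\wdw u_n)=v(f)\,\ol u_2\wdw\ol u_n$$
for units $u_i$. Every decomposable element of positive degree is a multiple of an element of this form, so $\partial_v$ preserves decomposability. If $u$ is a wedge product of units, then $\partial_v(b\wedge u)=\partial_v(b)\wedge\ol u$.

Let $y_1,\dots,y_q$ be the coordinates on $\square^q$. A \emph{face} is defined by equations $y_i\in\{0,\infty\}$, and $\square^q$ itself counts as a face. The group $z_r(X,q)$ is spanned by the subvarieties of $X\times\square^q$ of dimension $r+q$ meeting all faces properly, modulo the \emph{degenerate} ones, which are the preimages under the coordinate projections $\square^q\to\square^{q-1}$. The differential is $\delta=\sum_i(-1)^{i-1}(\delta_i^0-\delta_i^\infty)$, where $\delta_i^\epsilon$ is the intersection with $\{y_i=\epsilon\}$. We use three standard facts.

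\begin{theorem}
\label{th:standard}
\begin{enumerate}
\item For a closed subset $Z\subset X$, the restriction
$$z_r(X,*)/z_r(Z,*)\to z_r(X\setminus Z,*)$$
is a quasi-isomorphism \cite{Blo94,Lev01}.
\item Let $V$ be smooth and projective, and fix finitely many subvarieties $C\subset V$. The cycles meeting $C\times F$ properly, for all these $C$ and all faces $F$, form a subcomplex of $z^m(V,*)$ whose inclusion is a quasi-isomorphism \cite[Part I, II.3.5]{Lev98}, \cite[\S1]{KL08}.
\item If $V$ is smooth, projective and paved by affine spaces, the external product gives an isomorphism $\bigoplus_iCH^i(V)\otimes CH^{m-i}(K,q)\cong CH^m(V,q)$.
\end{enumerate}
\end{theorem}

The third item follows from the first and homotopy invariance.

For toric varieties we follow \cite{Ful93}. A complete fan $\Sigma$ in $\R^n$ defines a compactification $P_\Sigma$ of $T^n$, with one orbit $O_\sigma$ of codimension $\dim\sigma$ for each cone $\sigma\in\Sigma$. Call $\Sigma$ \emph{regular} if $P_\Sigma$ is smooth and projective. In this case $P_\Sigma$ is paved by affine spaces, and its Chow groups are spanned by the orbit closures. Given finitely many rational polyhedral cones, there is a regular fan in which each of them is a union of cones.

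Finally, we need two results from birational geometry.

\begin{theorem}
\label{th:Iitaka}
Let $k$ be an algebraically closed field of characteristic zero.
\begin{enumerate}
\item A subvariety of $T^n_k$ which is preserved by only finitely many translations is of logarithmic general type \cite{Iit76,Abr94}.
\item A smooth variety of logarithmic general type has a finite automorphism group \cite[Chapter 11]{Iit82}.
\end{enumerate}
\end{theorem}

\subsection{Definition of the differential}
\label{sub:def}
Consider a pair $(L,x)$, where $L/K$ is a finitely generated extension of transcendence degree $p$ and $x\colon\spec L\to X$ is a $K$-morphism. A \emph{model} of $(L,x)$ is a variety $Y$ with function field $L$ and a morphism $Y\to X$ extending $x$. Models proper over $X$ exist, and any two are dominated by a third. By \eqref{rel:alt}, the symbol $[Y,a,f]$ therefore depends only on $(L,x)$ and $a$. We write it as $[L,a,x]$ or $[L,a]$. Relation \eqref{rel:alt} becomes
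\begin{equation}
\label{rel:field}
[L',a]=[L':L]\,[L,a]\qquad\text{for every finite extension }L'/L.
\end{equation}

A \emph{divisor} of $(L,x)$ is a normalized discrete valuation $v$ of $L/K$ such that $\kappa(v)$ has transcendence degree $p-1$ and $x$ extends to the valuation ring. The field $\kappa(v)$ is finitely generated, and the extension of $x$ gives a morphism $\spec\kappa(v)\to X$. We put
\begin{equation}
\label{eq:d}
d[L,a]=\sum_v[\kappa(v),\partial_va]\in\Theta_{p-1,n-1}(X),
\end{equation}
where the sum is over all divisors of $(L,x)$.

\subsection{The outline of the paper}
Sections \ref{sec:well} and \ref{sec:properties} prove Theorems \ref{th:properties} and \ref{th:coinvariants}. In Section \ref{sec:double} we build a double complex out of cycles on $\square^q\times T^n$. Its row $n=0$ is Bloch's complex of $K$, and its column $q=0$ is $\Theta(K,m)$. Section \ref{sec:rows} shows that the other rows are acyclic. This is the main step: the squaring map of $T^n$ acts as $2^n$ on such a row, but its eigenvalues on the relevant homology groups are smaller. Section \ref{sec:columns} shows that the other columns are acyclic, and Section \ref{sec:proof} concludes.

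Several ingredients come from earlier work. Section \ref{sec:well} adapts \cite[\S2]{Bol23}. Restoring proper intersections by toric blow-ups is the idea of \cite{Blo94}, and Lemma \ref{lem:fans}(2) is a form of Tevelev's tropical compactification \cite{Tev07}. Decomposing cycle groups under multiplication by an integer is Beauville's method \cite{Bea86}; it has been applied to Gersten complexes of tori in \cite{SV24,Xu26}. We combine it with the ``center kills'' argument of group homology \cite{Dup01}. The homotopy in Section \ref{sec:columns} is modelled on those of Rost \cite{Ros96}.

\section{The complex $\Theta(X,m)$ is well-defined}
\label{sec:well}
In this section we establish the following.

\begin{theorem}
\label{th:well}
The sum \eqref{eq:d} is finite, is compatible with the relations, and satisfies $d^2=0$. Let $a=f_1\wdw f_n$, and let $Y$ be a smooth model, proper over $X$, on which the divisors of the $f_i$ are supported on a simple normal crossing divisor. Then only the prime divisors of $Y$ contribute to \eqref{eq:d}.
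\end{theorem}

The last statement shows that $\Theta(X,m)\to\Lambda(X,m)$ commutes with the differentials.

\subsection{Two vanishing lemmas}
Both lemmas are due to Bolbachan. We include the proofs to show that they do not use additivity.

\begin{lemma}
\label{lem:vanishing}
Let $L_0\subset L$ be a subfield over which $x$ is defined, and suppose that $L/L_0$ has transcendence degree $c\ge1$. Let $u$ be a decomposable element defined over $L_0$, and let $b$ be a decomposable element of degree at most $c$ defined over $L$. Then $[L,b\wedge u]=0$.
\end{lemma}

\begin{proof}
We may assume $b=g_1\wdw g_e$. Put $a=b\wedge u$ and $L_1=L_0(g_1,\dots,g_e)$.

If $L/L_1$ is not algebraic, then $L$ is finite over a subfield $L_2(t)$ with $L_2\supset L_1$ and $t$ transcendental over $L_2$. Relation \eqref{rel:field} for the embedding $t\mapsto t^2$ gives $[L_2(t),a]=2[L_2(t),a]$. So this symbol vanishes, and so does its multiple $[L,a]$.

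If $L/L_1$ is algebraic, then $e=c$ and the $g_i$ are algebraically independent over $L_0$. The automorphism $g_1\mapsto g_1^{-1}$ of $L_1$ sends $a$ to $-a$. Hence $[L_1,a]=0$ and $[L,a]=0$.
\end{proof}

\begin{lemma}
\label{lem:contracted}
Let $v$ be a divisor of $(L,x)$ whose center on a model $Y$ is a point $y$ of codimension $c\ge2$. Let $a=b\wedge u$, where $b$ is decomposable of degree at most $c$ and $u$ is a wedge product of units of $\mathcal O_{Y,y}$. Then $[\kappa(v),\partial_va]=0$.
\end{lemma}

\begin{proof}
We have $\partial_va=\partial_v(b)\wedge\ol u$, where $\ol u$ is defined over $\kappa(y)$ and $\partial_v(b)$ has degree at most $c-1$. The extension $\kappa(v)/\kappa(y)$ has transcendence degree $c-1$. Apply Lemma \ref{lem:vanishing}.
\end{proof}

\subsection{A formula for the differential}
Every differential in the paper is computed by the next proposition. Let $V$ be a smooth variety with a simple normal crossing divisor $E=\bigcup_iE_i$, and write $E_I=\bigcap_{i\in I}E_i$. Let $g_1,\dots,g_n$ be invertible functions on $V\setminus E$, and put $a=g_1\wdw g_n$. Then $\partial_{E_i}a$ is a multiple of a wedge product of invertible functions on $E_i\setminus\bigcup_{j\ne i}E_j$.

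\begin{proposition}
\label{prop:boundary}
Let $Z\subset X\times V$ be a subvariety such that $Z\cap(X\times E_I)$ has codimension at least $|I|$ in $Z$ for every $I$. Write $Z\cdot(X\times E_i)=\sum_Cn_{i,C}\,C$. Among the divisors having a center on $Z$, only finitely many contribute to $d[K(Z),a|_Z]$, and their total contribution is
$$\sum_i\sum_Cn_{i,C}\,[K(C),(\partial_{E_i}a)|_C].$$
\end{proposition}

\begin{proof}
We may assume $n\ge1$. Let $y\in Z$ be a point of codimension $c\ge 1$, and let $I$ be the set of those $i$ for which $y\in X\times E_i$. Then $|I|\le c$. The monomials in $g_1,\dots,g_n$ of order zero along all $E_i$, $i\in I$, form a saturated subgroup of $\Z^n$ of corank at most $|I|$. So $a=b\wedge u$, where $b$ is decomposable of degree at most $|I|$ and $u$ is a wedge product of units at $y$.

If $c\ge2$, the divisors centered at $y$ contribute nothing by Lemma \ref{lem:contracted}. If $I$ is empty, their tame symbols vanish. Otherwise $I=\{i\}$, the point $y$ is the generic point of one of the varieties $C$, and we can write $a=g\wedge u$ for a monomial $g$. By \eqref{rel:field} and \cite[Example 1.2.3]{Ful98}, the divisors centered at $y$ contribute
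$$\sum_vv(g)\,[\kappa(v):K(C)]\,[K(C),\ol u]=\ord_C(g)\,[K(C),\ol u].$$
It remains to note that $\ord_C(g)=n_{i,C}\ord_{E_i}(g)$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th:well}]
A model $Y$ as in the statement exists by resolution of singularities. Since it is proper over $X$, every divisor of $(L,x)$ has a center on it. Proposition \ref{prop:boundary}, applied to $V=Y$ and to the graph of $Y\to X$, gives the finiteness and the last statement.

Compatibility with \eqref{rel:scalar} is clear. Let $L'/L$ be finite. The divisors of $L'$ are the extensions $v'$ of divisors $v$ of $L$. If $v'$ has ramification index $e$ and residue degree $f$, then $[\kappa(v'),\partial_{v'}a]=ef\,[\kappa(v),\partial_va]$. The sum of the numbers $ef$ over all extensions of $v$ is $[L':L]$. So $d$ is compatible with \eqref{rel:field}.

Let $D_i$ be the components of the normal crossing divisor on $Y$. Each $D_i$ is again a model of the required kind for $\partial_{D_i}a$. Hence
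$$d^2[L,a]=\sum_{i\ne j}\ \sum_{C\subset D_i\cap D_j}[K(C),\partial_C\partial_{D_i}a],$$
where $C$ runs over irreducible components. At the generic point of $C$, the $f_k$ lie in the group generated by the units and by local equations $\pi_i,\pi_j$ of $D_i,D_j$. On wedge products of these generators one checks directly that $\partial_C\partial_{D_i}=-\partial_C\partial_{D_j}$. So the two terms indexed by $C$ have the form $[K(C),a']$ and $[K(C),-a']$, and they cancel by \eqref{rel:scalar}.
\end{proof}

\section{Properties of the complex $\Theta(X,m)$}
\label{sec:properties}
The first three subsections prove Theorem \ref{th:properties}.

\subsection{Pushforward and localization}
\label{sub:localization}
For a proper morphism $\psi\colon X\to X'$ put $\psi_*[L,a,x]=[L,a,\psi\circ x]$. By the valuative criterion, $(L,x)$ and $(L,\psi\circ x)$ have the same divisors, so $\psi_*$ commutes with $d$.

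The relations do not change the image point of $x$. Therefore
\begin{equation}
\label{eq:points}
\Theta_{p,n}(X)=\bigoplus_{\xi\in X}\Theta_{p-\dim\xi,\,n}(\kappa(\xi)),
\end{equation}
where each summand is formed over the ground field $\kappa(\xi)$. For a generator in the summand of $\xi$, a divisor $v$ contributes to the summand of a specialization of $\xi$. It contributes to that of $\xi$ itself exactly when $v$ is trivial on $\kappa(\xi)$. So for closed $Z$, the summands with $\xi\in Z$ form the subcomplex $\Theta_{(r)}(Z)$, and the quotient is $\Theta_{(r)}(X\setminus Z)$. If $\eta$ is a generic point of $X$, the direct limit of $\Theta_{(r)}(U)$ over the open neighborhoods $U$ of $\eta$ is $\Theta_{(r-\dim\eta)}(\kappa(\eta))$.

\begin{proof}[The proof of Corollary \ref{cor:reciprocity}]
The norm is the pushforward. For $X=C$, the residue $\partial_x$ is the component of $d$ which goes from the generic summand of \eqref{eq:points} to the summand of $x$. Let $h$ be the restriction to the generic summand of the pushforward along $C\to\spec K$. The formula says that this pushforward commutes with $d$.
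\end{proof}

\subsection{The product}
For proper varieties $Y,Y'$ over $K$, let $Y_\alpha$ be the irreducible components of the reduced scheme $Y\times Y'$. Put
$$[Y,a]\cdot[Y',a']=\sum_\alpha[Y_\alpha,a\wedge a'].$$
This respects the relations, since a finite field extension keeps its degree after base change. The product is associative and graded commutative because the exterior product is. The Leibniz rule follows from Theorem \ref{th:well}, applied to a product of two normal crossing models.

\subsection{The map from Bloch's complex}
\label{sub:W}
For an admissible subvariety $Z\subset X\times\square^n$ put
$$\W(Z)=[K(Z),y_1\wdw y_n].$$
Degenerate subvarieties go to zero by Lemma \ref{lem:vanishing}. Every divisor $v$ has a center on $X\times(\PP^1)^n$. If this center lies in some $\{y_i=1\}$, then $y_i$ is a unit with residue $1$, and the tame symbol vanishes. All other divisors have a center on $Z$. Proposition \ref{prop:boundary} with $V=\square^n$ now gives $d\W=\W\delta$.

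The map $\W$ commutes with pushforward along closed embeddings and with restriction to open subsets. For $X=\spec K$ it takes the external product of cycles to the product above. So $\bigoplus_m\Theta(K,m)$ receives a morphism of differential algebras from the cycle algebra of Bloch and K\v r\'\i\v z \cite{BK94}.

\subsection{Cycles on tori}
Let $t_1,\dots,t_n$ be the coordinates on $T^n$ and $\omega=t_1\wdw t_n$. For a subvariety $Z\subset X\times T^n$ put $\langle Z\rangle=[K(Z),\omega|_Z]$, and extend this to cycles by linearity. Let $\I$ act on cycles by
\begin{equation}
\label{eq:action}
g\cdot Z=(\det g)^{-1}g_*Z.
\end{equation}

\begin{proof}[The proof of Theorem \ref{th:coinvariants}]
Since $g^*\omega=(\det g)\,\omega$, relation \eqref{rel:field} gives $\langle g\cdot Z\rangle=\langle Z\rangle$. A non-rigid subvariety has the form $Z'\times\Gm$ in suitable coordinates, so its symbol vanishes by Lemma \ref{lem:vanishing}. Thus $Z\mapsto\langle Z\rangle$ is defined on the quotient $Q$ described in the theorem.

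We construct the inverse map. For a pair $(L,x)$ and a tuple $f\in T^n(L)$, let $Z\subset X\times T^n$ be the closure of the image of $(x,f)$. Put $\operatorname{cyc}(f)=[L:K(Z)]\,Z$ if this degree is finite, and $\operatorname{cyc}(f)=0$ otherwise. Then $g_*\operatorname{cyc}(f)=\operatorname{cyc}(g(f))$. By \eqref{rel:field} and Lemma \ref{lem:vanishing}, we have $\langle\operatorname{cyc}(f)\rangle=[L,f_1\wdw f_n]$.

Send $[L,0]$ to zero, and send $[L,a]$ to $\lambda\operatorname{cyc}(f)$ if $a=\lambda f_1\wdw f_n\ne0$. Suppose also $a=\lambda'f'_1\wdw f'_n$. The tuples $f$ and $f'$ span the same subspace of $L^\times\otimes\Q$, so $g(f)=g'(f')$ for some $g,g'\in\I$. Then $\lambda/\det g=\lambda'/\det g'$, and hence $\lambda\operatorname{cyc}(f)=\lambda'\operatorname{cyc}(f')$ in $Q$. The relations \eqref{rel:scalar} and \eqref{rel:field} are clearly respected.

To see that the maps are mutually inverse, it remains to show that $Z=0$ in $Q$ when $\omega|_Z=0$. In this case some non-trivial character equals $1$ on $Z$. After applying an isogeny we may assume $Z\subset\{t_1=1\}$. The isogeny $g$ which squares $t_1$ then fixes $Z$ pointwise. So $Z=g_*Z=2Z$ in $Q$.
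\end{proof}

\section{A double complex of cycles on $\square^q\times T^n$}
\label{sec:double}
From now on the weight $m$ is fixed, and $T=T^n$.

\subsection{Admissible cycles}
Let $S$ be a variety and $Z\subset S\times T$ a subvariety of codimension $m$. For a complete fan $\Sigma$, let $\ol Z$ be the closure of $Z$ in $S\times P_\Sigma$.

\begin{definition}
Let $F\subset S$ be a subvariety. We say that $Z$ is \emph{$\Sigma$-proper over $F$} if for every $\sigma\in\Sigma$ the set $\ol Z\cap(F\times O_\sigma)$ has codimension at least $m$ in $F\times O_\sigma$. For $S=\square^q$, we call $Z$ \emph{admissible} if there is a fan $\Sigma$ such that $Z$ is $\Sigma$-proper over every face.
\end{definition}

For $n=0$ this is Bloch's condition. For $q=0$ it is no condition at all, by the second item of the next lemma.

\begin{lemma}
\label{lem:fans}
\begin{enumerate}
\item If $Z$ is $\Sigma$-proper over $F$ and $\Sigma'$ refines $\Sigma$, then $Z$ is $\Sigma'$-proper over $F$.
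\item Every $Z\subset S\times T$ is $\Sigma$-proper over $S$ for some regular fan $\Sigma$.
\item Let $S=\square^q$ and $g\in\I$. Each of the properties ``admissible'', ``rigid'' and ``degenerate'' holds for $Z$ if and only if it holds for $g(Z)$.
\item Let $T=T'\times T''$. A subvariety $Z'\subset\square^q\times T'$ is admissible if and only if $Z'\times T''$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The morphism $P_{\Sigma'}\to P_\Sigma$ maps the closure of $Z$ to the closure of $Z$. It maps each orbit onto an orbit by a flat morphism.

(2) Let $p=\dim Z$. Choose a smooth model $Y$ of $K(Z)$, proper over $S$, on which the divisors of $t_1,\dots,t_n$ are supported on a simple normal crossing divisor $\bigcup D_i$. Let $\nu_i\in\Z^n$ be the vector of orders of the $t_k$ along $D_i$. Let $\tau_I$ be the cone generated by the $\nu_i$, $i\in I$. Choose a regular fan $\Sigma$ in which every $\tau_I$ is a union of cones.

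Let $z$ be a point of $\ol Z\cap(S\times O_\sigma)$, with $\sigma\ne0$. We must show that $\dim z\le p-\dim\sigma$. Choose a discrete valuation $v$ of $K(Z)$ centered at $z$. Let $y$ be its center on $Y$, and let $I$ be the set of those $i$ with $y\in D_i$. The vector $(v(t_1),\dots,v(t_n))$ lies both in $\tau_I$ and in the relative interior of $\sigma$. Hence $\sigma\subset\tau_I$.

The field $\kappa(z)$ is generated by the residue field of the image of $z$ in $S$, which lies in $\kappa(y)$, and by the residues of the characters orthogonal to $\sigma$. The characters orthogonal to $\tau_I$ are units at $y$, so their residues lie in $\kappa(y)$ as well. Therefore
$$\dim z\le\dim y+\dim\tau_I-\dim\sigma\le(p-|I|)+|I|-\dim\sigma.$$

(3) The isogeny extends to a finite morphism $P_\Sigma\to P_{g\Sigma}$, under which the preimage of $O_{g\sigma}$ is $O_\sigma$. This settles admissibility. A subvariety is non-rigid if it is invariant under a subtorus of positive dimension. It is degenerate if it is invariant under the translations of one factor $\square\cong\A^1$. Invariance under a connected group passes from $Z$ to $g(Z)$. It also passes back, since $Z$ is an irreducible component of $g^{-1}(g(Z))$.

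(4) If $Z'$ is admissible, use a product fan. Conversely, by (1) we may assume that the cocharacter space of $T'$ is a union of cones of $\Sigma$. These cones form a complete fan $\Sigma'$ for $T'$. The variety $P_{\Sigma'}\times T''$ is open in $P_\Sigma$, and the closure of $Z'\times T''$ there is $\ol{Z'}\times T''$.
\end{proof}

\subsection{The double complex}
Let $A_q(T)$ be the vector space spanned by the admissible subvarieties of $\square^q\times T$ of codimension $m$. Intersections with faces and preimages under the projections $\square^q\to\square^{q-1}$ preserve admissibility, so $q\mapsto A_q(T)$ is a cubical vector space. These operations commute with $g_*$ and preserve the span of the non-rigid subvarieties.

Let $B_{q,n}\subset\Theta_{q+n-m,\,n}(\square^q)$ be the image of $A_q(T^n)$ under $Z\mapsto\langle Z\rangle$. By Lemma \ref{lem:fans}(3), the admissible subvarieties span a direct summand of the $\I$-module of all cycles. So by Theorem \ref{th:coinvariants}, the group $B_{q,n}$ is the group of $\I$-coinvariants of $A_q(T^n)$ modulo the non-rigid subvarieties. In particular $q\mapsto B_{q,n}$ is a cubical vector space. Put $B_q=\bigoplus_nB_{q,n}$.

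\begin{proposition}
\label{prop:cubical}
The subspace $B_q\subset\Theta(\square^q,m)$ is a subcomplex. The face and degeneracy maps commute with $d$.
\end{proposition}

\begin{proof}
Let $Z$ be admissible, and choose a regular fan $\Sigma$ such that $Z$ is $\Sigma$-proper over all faces. Let $D_\rho$ be the boundary divisor of $P_\Sigma$ attached to a ray $\rho$. Proposition \ref{prop:boundary} with $X=\square^q$ and $V=P_\Sigma$ gives
\begin{equation}
\label{eq:toric_d}
d\langle Z\rangle=\sum_\rho\pm\langle\ol Z\cdot D_\rho\rangle.
\end{equation}
Here the cycle $\ol Z\cdot D_\rho$ is restricted to $\square^q\times O_\rho$, the orbit $O_\rho$ is identified with $T^{n-1}$, and the sign compares $\partial_{D_\rho}\omega$ with the element $\omega$ of $T^{n-1}$. The divisor $D_\rho$ is a toric compactification of $O_\rho$ whose orbits are orbits of $P_\Sigma$. So all components of $\ol Z\cdot D_\rho$ are admissible.

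Let $F$ be a face of codimension one. The cycle $\ol Z\cdot F$ has no component in the toric boundary, so it is the closure of $Z\cdot F$. We have $(\ol Z\cdot F)\cdot D_\rho=(\ol Z\cdot D_\rho)\cdot F$ as cycles, because the two Cartier divisors meet properly on $\ol Z$ \cite[Theorem 2.4]{Ful98}. So the face maps commute with $d$. For the degeneracy maps this is clear from \eqref{eq:toric_d}.
\end{proof}

Let $C_{q,n}$ be the quotient of $B_{q,n}$ by the images of the degeneracy maps. The groups $C_{q,n}$, $q,n\ge0$, form a double complex with commuting differentials $\delta$ and $d$. By construction and Lemma \ref{lem:fans}(2),
\begin{equation}
\label{eq:edges}
C_{*,0}=z^m(K,*),\qquad C_{0,*}=\Theta(K,m).
\end{equation}

\section{The rows are acyclic}
\label{sec:rows}
This section is devoted to the following statement.

\begin{theorem}
\label{th:rows}
For $n\ge1$ the complex $(C_{*,n},\delta)$ is acyclic.
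\end{theorem}

Let $\cA(T)$ be the complex obtained from $A_*(T)$ by dividing out the degenerate subvarieties. Let $\ol\cA(T)$ be its quotient by the non-rigid subvarieties. Then $C_{*,n}$ is the complex of coinvariants of $\ol\cA(T)$ under the action \eqref{eq:action}. For an integer $N\ge1$, write $[N]\in\I$ for the $N$-th power map.

\subsection{The action of the squaring map}
\begin{proposition}
\label{prop:weights}
For $n\ge1$ the endomorphism $[2]_*-2^n$ of $\ol\cA(T)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $F_e\subset\cA(T)$ be spanned by the subvarieties which are invariant under a subtorus of codimension at most $e$. These are subcomplexes preserved by $[2]_*$. We have $F_0\cong z^m(K,*)$, $F_n=\cA(T)$ and $F_n/F_{n-1}=\ol\cA(T)$.

We first treat $F_n/F_0$. For a regular fan $\Sigma$, let $\cA_\Sigma\subset\cA(T)$ be spanned by the subvarieties which are $\Sigma$-proper over all faces. It contains $F_0$ and is preserved by $[2]_*$, since $[2]$ extends to a finite endomorphism of $P_\Sigma$ preserving each orbit. By Lemma \ref{lem:fans}(1), $\cA(T)$ is the filtered union of the $\cA_\Sigma$.

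Taking closures identifies $\cA_\Sigma$ with the subcomplex of $z^m(P_\Sigma,*)$ in Theorem \ref{th:standard}(2), for the collection of orbit closures. By items (2) and (3) of that theorem,
$$H_q(\cA_\Sigma)=\bigoplus_{i=0}^nCH^i(P_\Sigma)\otimes CH^{m-i}(K,q).$$
The group $H_q(F_0)$ maps isomorphically onto the summand $i=0$. So $H_q(\cA_\Sigma/F_0)$ is the sum of the others. The group $CH^i(P_\Sigma)$ is spanned by orbit closures of dimension $n-i$, and $[2]$ maps each of them to itself with degree $2^{n-i}$. Thus $[2]_*$ acts on the $i$-th summand by $2^{n-i}$. It follows that $[2]_*-2^n$ is a quasi-isomorphism on $\cA_\Sigma/F_0$, and hence on $F_n/F_0$.

Now let $0<e<n$. A subvariety is the preimage of a unique rigid subvariety of $\square^q\times T/T'$, where $T'$ is the largest subtorus preserving it. By Lemma \ref{lem:fans}(4),
$$F_e/F_{e-1}=\bigoplus_{T'}\ol\cA(T/T'),$$
where $T'$ runs over the subtori of codimension $e$. The map $[2]_*$ of $T$ acts on each summand as $2^{n-e}$ times the map $[2]_*$ of $T/T'$. By induction on $n$, the map $[2]_*-2^n$ is a quasi-isomorphism on $F_e/F_{e-1}$. So it is a quasi-isomorphism on $F_{n-1}/F_0$, and therefore on $F_n/F_{n-1}$.
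\end{proof}

\subsection{Stabilizers of subvarieties}
Taking coinvariants is not exact in general. To use Proposition \ref{prop:weights} we show that the terms of our complex have no higher group homology.

Let $G=\GL_n(\Q)$. It is obtained from $\I$ by inverting the central elements $[N]$. Let $\wt\cA$ be the corresponding localization of $\ol\cA(T)$ for the action \eqref{eq:action}. It is a complex of $G$-modules, and $\wt\cA_G=C_{*,n}$.

By Lemma \ref{lem:fans}(3), an isogeny takes each basis vector of $\ol\cA(T)$ to a non-zero multiple of a basis vector. So each term of $\wt\cA$ is a direct sum of lines permuted by $G$. Every orbit contains the line spanned by a rigid subvariety $Z\subset\square^q\times T$. The stabilizer of this line is
$$\Gamma_Z=\{g\in G\mid Ng\in\I\text{ and }(Ng)(Z)=[N](Z)\text{ for some }N\ge1\},$$
and it acts on the line by a character $\chi_Z$.

\begin{lemma}
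\label{lem:finite}
Let $Z$ be rigid, and suppose that no non-trivial character of $T$ equals $1$ on $Z$. Then $\Gamma_Z$ is finite.
\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of the function field of the image of $Z$ in $\square^q$. Let $Y\subset T_k$ be an irreducible component of the geometric generic fiber of $Z$ over this image. All components are conjugate, while subtori and characters are defined over $\Q$. So $Y$ is rigid, and no non-trivial character equals $1$ on it.

Call two components equivalent if they have the same image under some $[N]$. The group $\Gamma_Z$ permutes the finitely many equivalence classes. It therefore suffices to show that the group $\Gamma_Y$, defined by the same formula, is finite.

The group $\Stab Y$ of translations preserving $Y$ is finite. For an isogeny $h$, the components of $h^{-1}(h(Y))$ are the translates of $Y$ by $\ker h$. It follows that $\Stab h(Y)=h(\Stab Y)$, and that $Y\to h(Y)$ has degree $|\ker h\cap\Stab Y|$. Replacing $Y$ by a suitable $[N](Y)$, which does not change $\Gamma_Y$, we may assume that $\Stab Y$ is trivial. Then $Y\to h(Y)$ is finite and birational for every isogeny $h$.

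Let $\nu\colon\wt Y\to Y$ be the normalization, and let $g\in\Gamma_Y$. For suitable $N$, both $(Ng)\circ\nu$ and $[N]\circ\nu$ are normalizations of the same variety. So there is an automorphism $\alpha$ of $\wt Y$ with
$$(Ng)\circ\nu=[N]\circ\nu\circ\alpha.$$
The coordinates $t_i$ are linearly independent in $k(Y)^\times\otimes\Q$, so $\alpha$ determines $g$.

It remains to see that $\wt Y$ has finitely many automorphisms. This is trivial if $Y$ is a point. Otherwise $Y$ is of logarithmic general type by Theorem \ref{th:Iitaka}(1). The same then holds for the smooth locus of $\wt Y$, which is an open subset of a resolution of $Y$. This locus is preserved by all automorphisms of $\wt Y$, and Theorem \ref{th:Iitaka}(2) applies.
\end{proof}

\begin{lemma}
\label{lem:subgroup}
Suppose that some non-trivial character of $T$ equals $1$ on $Z$. Then $H_i(\Gamma_Z,\chi_Z)=0$ for all $i\ge0$.
\end{lemma}

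\begin{proof}
Replacing $Z$ by its image under an isogeny, we may assume that $Z\subset\square^q\times T'$ with $T'=T^{n-e}\times\{1\}$ and $e\ge1$, and that no non-trivial character of $T'$ equals $1$ on $Z$. Then $T'$ is the smallest subtorus containing $[N](Z)$, for every $N$. So $\Gamma_Z$ preserves the subspace $\Q^{n-e}$ of cocharacters of $T'$.

Let $H\subset G$ be the subgroup fixing $\Q^{n-e}$ pointwise. It is a normal subgroup of $\Gamma_Z$, and $\chi_Z=\det^{-1}$ on $H$ by \eqref{eq:action}. We have $H=U\rtimes\GL_e(\Q)$, where $U=\Hom(\Q^e,\Q^{n-e})$. The central element $2\in\GL_e(\Q)$ acts on $U$ by $1/2$. So it acts on
$$H_j(U,\chi_Z)=\Lambda^jU\otimes\chi_Z$$
by $2^{-j-e}\ne1$. A central element acts trivially on group homology, so the homology of $\GL_e(\Q)$ with these coefficients vanishes. Two applications of the Hochschild--Serre spectral sequence give $H_*(H,\chi_Z)=0$ and then $H_*(\Gamma_Z,\chi_Z)=0$.
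\end{proof}

\begin{proof}[The proof of Theorem \ref{th:rows}]
Each term of $\wt\cA$ is a direct sum of modules induced from the characters $\chi_Z$. By Shapiro's lemma and Lemmas \ref{lem:finite} and \ref{lem:subgroup}, these terms have no $G$-homology in positive degrees. The complex is bounded below. So a $G$-equivariant quasi-isomorphism of $\wt\cA$ with itself induces a quasi-isomorphism on $\wt\cA_G$.

Let $\gamma\in G$ be the scalar matrix $2$. It acts as $2^{-n}[2]_*$. By Proposition \ref{prop:weights} and the exactness of localization, the equivariant map $\gamma-1$ is a quasi-isomorphism of $\wt\cA$. It induces the zero map on $\wt\cA_G=C_{*,n}$. Hence this complex is acyclic.
\end{proof}

\section{The columns are acyclic}
\label{sec:columns}
The counterpart of Theorem \ref{th:rows} is the following.

\begin{theorem}
\label{th:columns}
For $q\ge1$ the complex $(C_{q,*},d)$ is acyclic.
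\end{theorem}

\subsection{The homotopy}
Identify $\square^q$ with $\A^q$ by the coordinates $1/(1-y_i)$. For a point $s\in\A^q(K)$ define
$$H_s\colon\Theta_{p,n}(\A^q)\to\Theta_{p+1,n+1}(\A^q),\qquad H_s[L,a,x]=[L(t),\ t\wedge a,\ (1-t)x+ts].$$
This respects the relations. For a subvariety $Z\subset\A^q\times T$ of codimension $m$ we have $H_s\langle Z\rangle=\langle Z^s\rangle$. Here $Z^s\subset\A^q\times\Gm\times T$ is the closure of the set of points $((1-t)x+ts,\,t,\,\xi)$ with $(x,\xi)\in Z$. It has codimension $m$ as well.

Let $\pr^*\colon B_0\to B_q$ be the composite of degeneracy maps.

\begin{proposition}
\label{prop:homotopy}
Let $Z$ be admissible. For all $s$ in a dense open subset of $\A^q$, the subvariety $Z^s$ is admissible and
$$dH_s\langle Z\rangle+H_sd\langle Z\rangle\equiv\langle Z\rangle\pmod{\pr^*B_0}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:fans}(1) and (2), there is a regular fan $\Sigma$ such that $Z$ is $\Sigma$-proper over all faces and the closure of $Z$ in $\PP^q\times T$ is $\Sigma$-proper over $\PP^q$. Let $\widehat Z$ be the closure of $Z$ in $\PP^q\times P_\Sigma$. Then $\widehat Z_\sigma=\widehat Z\cap(\PP^q\times O_\sigma)$ has codimension at least $m$ in $\PP^q\times O_\sigma$.

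Let $M$ be the closure of $Z^s$ in $\A^q\times\PP^1\times P_\Sigma$. The formula
$$\varphi_s(x,t)=(1-t:x-ts)$$
defines a morphism $(\A^q\times\PP^1)\setminus\{(s,1)\}\to\PP^q$, with $\varphi_s(x,0)=x$ and $\varphi_s(x,\infty)=s$. Away from $\{(s,1)\}\times P_\Sigma$, the set $M$ lies in the preimage of $\widehat Z$ under $\varphi_s\times\mathrm{id}$.

\emph{Admissibility.} Let $S\subset\A^q$ be the complement of the faces of positive codimension, and take $s\in S$. Let $F$ be a face of positive codimension. We claim that for general $s$, the set $M$ has codimension at least $m$ in $F\times O\times O_\sigma$, for every $\sigma$ and each of the three orbits $O$ of $\PP^1$.

For $O=\{0\}$ this is the admissibility of $Z$. For $O=\{\infty\}$ it holds because a general fiber of $\widehat Z_\sigma$ over $\PP^q$ has codimension at least $m$ in $O_\sigma$. For $O=\Gm$ consider the morphism
$$F\times\Gm\times S\to\PP^q,\qquad(x,t,s)\mapsto\varphi_s(x,t).$$
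It is flat, since $(x,t,s)\mapsto(x,\,1-t,\,x-ts)$ is an open embedding into $F\times(\A^{q+1}\setminus0)$. So the preimage of $\widehat Z_\sigma$ in $F\times\Gm\times S\times O_\sigma$ has codimension at least $m$. The same then holds in the fiber over a general $s$. This proves the claim.

Thus $Z^s$ is proper over every face of positive codimension for the fan of $\PP^1\times P_\Sigma$. By Lemma \ref{lem:fans}(2) it is proper over $\A^q$ for some other fan. A common refinement shows that $Z^s$ is admissible.

\emph{The differential.} Divisors centered in $\{t=1\}$ do not contribute to $d\langle Z^s\rangle$, because $t$ has residue $1$ there. For the others we apply Proposition \ref{prop:boundary} with $X=\A^q$ and $V=\square\times P_\Sigma$.

Over $t\in\A^1\setminus\{1\}$, the map $(x,t)\mapsto(\varphi_s(x,t),t)$ is an automorphism of $\A^q\times(\A^1\setminus\{1\})$. It identifies $M$ with $\ol Z\times(\A^1\setminus\{1\})$. Over $t=\infty$, the set $M$ lies in $\A^q\times\widehat Z_s$, where $\widehat Z_s\subset P_\Sigma$ is the fiber over $s$. For general $s$ this fiber meets each $O_\sigma$ in codimension at least $m$. So the hypothesis of the proposition holds, and there are three kinds of terms.

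The divisor $t=0$ gives $\langle Z\rangle$. The intersections of $M$ with the $D_\rho$ have no component in $t=\infty$, so they can be computed in the product description. Since $\partial_{D_\rho}(t\wedge\omega)=-t\wedge\partial_{D_\rho}\omega$, formula \eqref{eq:toric_d} shows that they give $-H_sd\langle Z\rangle$. Finally, a component of $M\cap\{t=\infty\}$ has codimension $m$ in $\A^q\times P_\Sigma$, so it is a component of $\A^q\times\widehat Z_s$. Its contribution therefore lies in $\pr^*B_0$.
\end{proof}

\subsection{The proof of Theorem \ref{th:columns}}
We first show that $\pr^*\colon B_0\to B_q$ is a quasi-isomorphism. Restriction to a vertex is a left inverse, so $\pr^*$ is injective, and injective on homology. Let $z\in B_q$ be closed, and write it as a finite combination of symbols of admissible subvarieties. As $K$ is infinite, one point $s\in\A^q(K)$ satisfies Proposition \ref{prop:homotopy} for all of them. Then $H_sz\in B_q$ and $z=dH_sz+\pr^*z'$ for some $z'\in B_0$. The element $z'$ is closed because $\pr^*$ is injective.

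So the map from the constant cubical complex $B_0$ to the cubical complex $q\mapsto B_q$ is a quasi-isomorphism for every $q$. For a cubical object, the quotient of the $q$-th term by the degenerate part is a functorial direct summand, namely the intersection of the kernels of the maps $\delta_i^\infty$. For a constant cubical object this summand is zero when $q\ge1$. Hence $C_{q,*}$ is acyclic. \qed

\section{The proof of the main theorem}
\label{sec:proof}

\subsection{The case of a field}
Let $X=\spec K$ and $r=-m$. Let $\mathrm{Tot}$ be the total complex of $C_{*,*}$, with differential $\delta+(-1)^qd$. By \eqref{eq:edges} we have inclusions of subcomplexes
$$z^m(K,*)\xrightarrow{\ \iota_1\ }\mathrm{Tot}\xleftarrow{\ \iota_2\ }\Theta(K,m).$$
The double complex lies in the first quadrant. So $\iota_1$ is a quasi-isomorphism by Theorem \ref{th:rows}, and $\iota_2$ is one by Theorem \ref{th:columns}.

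Define $\Pi\colon\mathrm{Tot}\to\Theta(K,m)$ by
$$\Pi[L,a,(y_1,\dots,y_q)]=[L,\ y_1\wdw y_q\wedge a].$$
This formula makes sense and respects the relations on those summands of \eqref{eq:points} whose points lie in no face of positive codimension. The group $B_q$ is contained in their sum. Degenerate elements go to zero by Lemma \ref{lem:vanishing}.

We check that $\Pi$ is a morphism of complexes. Let $Z$ be $\Sigma$-proper over all faces, with $\Sigma$ regular. As in Section \ref{sub:W}, the divisors centered in some $\{y_i=1\}$ do not contribute to $d\,\Pi\langle Z\rangle$. For the others apply Proposition \ref{prop:boundary} with $X=\spec K$ and $V=\square^q\times P_\Sigma$. The faces of the cube give $\Pi\delta\langle Z\rangle$. By \eqref{eq:toric_d}, the toric divisors give $(-1)^q\Pi d\langle Z\rangle$.

By definition $\Pi\circ\iota_2$ is the identity and $\Pi\circ\iota_1=\W$. The first equality shows that $\Pi$ is a quasi-isomorphism. The second then shows that $\W$ is one.

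\subsection{The general case}
Both complexes depend only on $X_{\mathrm{red}}$, so let $X$ be reduced. By Noetherian induction we may assume the theorem for all proper closed subsets of $X$. Let $\eta$ be a generic point of $X$, and let $Z$ run over the closed subsets not containing $\eta$.

The direct limit of the complexes $z_r(X\setminus Z,*)$ is $z_{r-\dim\eta}(\kappa(\eta),*)$. By Theorem \ref{th:standard}(1) and Section \ref{sub:localization}, the map $\W$ gives a morphism from the distinguished triangle
$$\varinjlim_Zz_r(Z,*)\to z_r(X,*)\to z_{r-\dim\eta}(\kappa(\eta),*)$$
to the distinguished triangle
$$\varinjlim_Z\Theta_{(r)}(Z)\to\Theta_{(r)}(X)\to\Theta_{(r-\dim\eta)}(\kappa(\eta)).$$
It is a quasi-isomorphism on the first terms by the induction hypothesis, and on the third terms by the case of the field $\kappa(\eta)$. So it is a quasi-isomorphism on the middle terms. This completes the proof of Theorem \ref{th:main}. \qed

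\end{document}
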